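\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\title{Riemann surfaces with boundary which do not embed minimally in $\mathbb R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\op}{\operatorname}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\til}{\widetilde}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{subsection}

\begin{document}
\maketitle

\section{Introduction}

Every open Riemann surface is conformally a minimal surface in $\R^3$, if self-intersections are allowed \cite{AL}. It is also conformally an embedded surface in $\R^3$, if minimality is not required \cite{Rue}, and an embedded minimal surface in $\R^5$, by Alarc\'on, Forstneri\v c and L\'opez \cite{AFL}. For embedded minimal surfaces in $\R^3$ there are strong restrictions on the conformal type, due to Colding-Minicozzi \cite{CM08}, Meeks-Rosenberg \cite{MR} and Bernstein-Breiner \cite{BB}. These all assume that the surface is complete or proper. They leave open whether every compact Riemann surface with boundary is conformally an embedded minimal surface in $\R^3$. This is the analogue for minimal surfaces of the problem of embedding bordered Riemann surfaces in $\C^2$ \cite{FW}.

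In this note I show that the answer is no. For $g\ge 4$ and almost every pointed curve $(C,p)$ of genus $g$, the complement of a small disc around $p$ has no injective conformal minimal immersion in $\R^3$. I know of no earlier obstruction for a surface with boundary. The result follows from a compactness theorem of Koebe type. If $C$ has no symmetries, then any embeddings of larger and larger pieces of $C\setminus p$ have a subsequence converging, after rescaling, to a proper embedding of $C\setminus p$. No bound on area or curvature is assumed, and nothing is assumed about the position of the boundary.

The proof divides according to the behaviour of the Gauss maps. If they have a non-constant limit, the embeddings converge too. The limit is unstable, and this keeps all other sheets away from it and forces it to be proper. If the Gauss maps have a constant limit, the surfaces are stacks of nearly horizontal sheets. We show that passing from a point to the next sheet above it defines, in the limit, an automorphism of $C$, and that this cannot be the identity. If the Gauss maps blow up, we show that they do so along helicoidal columns with parallel axes. Passing to the next sheet now gives an anti-holomorphic involution of $C$.

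The structure theory of Colding and Minicozzi \cite{CM04} also produces columns, but it needs the boundary to be far away in $\R^3$, or in the induced metric \cite{CM08}. Our boundary is far away only conformally. The proposal to treat minimal embeddings like univalent functions, with the conformal type in place of completeness, is due to Fontenele and Xavier \cite{FX}. The statement they conjecture for embeddings of $\C$ is a special case of one step below, in section \ref{sec nonflat}. For surfaces with boundary, the main work lies in the two degenerate cases.

The method gives no estimate for the size of the disc to be removed. It also says nothing about embeddings in $\R^4$ or $\C^2$.

\section{Minimal embeddings of Riemann surfaces}

\subsection{Embeddings and helicoids}
By an \emph{embedding} of a Riemann surface I mean an injective conformal harmonic immersion $X$ into $\R^3$. Let $\nu$ be its Gauss map. In a local coordinate $x+iy$ put $\lambda=|X_x|$ and $\kappa=|\nu_x|$. Then
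\begin{equation}\label{eq gauss}
\Delta\log\lambda=\kappa^2,\qquad \lambda\kappa=|Q|,
\end{equation}
where $Q$, the coefficient of the Hopf differential, is holomorphic.

Once a unit vector $e$ has been chosen as the vertical, we write $F$ for the horizontal part of $X$, and $\sigma=|\nu\times e|$. Where $\sigma\le 1/2$, the map $F$ is a local diffeomorphism of dilatation $1+O(\sigma^2)$. It preserves or reverses orientation according to the sign of $\nu\cdot e$.

The helicoid is
$$H(x+iy)=(\sinh x\cos y,\ \sinh x\sin y,\ y).$$
It has $\nu\cdot e=\tanh x$ and $\sigma=\kappa=1/\lambda=1/\cosh x$. For $x\neq0$, the points on the same vertical line as $x+iy$ are $(-1)^kx+i(y+k\pi)$, $k\in\Z$.

We need the following two results about proper embeddings.
\begin{theorem}\label{thm cited}
\begin{enumerate}
\item \cite{MR} A non-flat, simply connected, properly embedded minimal surface in $\R^3$ is similar to the helicoid.
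\item \cite[Theorem 1.1]{BB} Let $C$ be compact, and let $X$ be a non-flat proper embedding of $C\setminus p$. After a rotation, the height differential $dx_3+i\,dx_3^*$ and the form $dG/G$ are meromorphic with double poles at $p$. Here $G$ is the stereographic projection of $\nu$.
\end{enumerate}
\end{theorem}

We write $\mc E(u)=\int|du|^2$, and $D(z,r)$ for a disc in the surface. The notation $a\lesssim b$ means that $a$ is at most a universal constant times $b$. Some standard analytic facts, labelled (A1) to (A4), are listed in the appendix.

\subsection{Surfaces with a small hole}
Let $C$ be a compact connected Riemann surface, and let $\Sigma=C\setminus p$. This includes the case $\Sigma=\C$. A \emph{core} of $\Sigma$ is the complement in $C$ of an open coordinate disc around $p$. A \emph{cutoff} is a smooth compactly supported function $\Sigma\to[0,1]$. There are cutoffs of arbitrarily small energy which equal $1$ on any given core.

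A \emph{sequence of embeddings on $\Sigma$} is a sequence of embeddings $X_n$ of open subsets of $\Sigma$, such that every core lies in the domain of $X_n$ for large $n$. We pass to subsequences without changing notation. Our main theorem is the following.

\begin{theorem}\label{thm main}
Suppose that $C$ has genus $g\ge 3$, and no holomorphic or anti-holomorphic automorphism other than the identity. Then every sequence of embeddings on $\Sigma$ has a subsequence which, after translations and dilations of $\R^3$, converges on compact sets to a proper embedding of $\Sigma$.
\end{theorem}

This is proved in the next section. Here we use it to solve the embedding problem.

\begin{theorem}\label{thm no}
Let $g\ge4$. For $(C,p)$ in an open subset of $\mc M_{g,1}$ of full measure, there is a closed disc $D$ around $p$ such that $C\setminus D$ has no injective conformal minimal immersion in $\R^3$.
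\end{theorem}

We must check that the limits given by theorem \ref{thm main} rarely exist.

\begin{lemma}\label{lem generic}
If $g\ge4$, then for almost every $(C,p)$ the surface $C\setminus p$ has no proper embedding.
\end{lemma}
\begin{proof}
We work in Teichm\"uller space, which has real dimension $6g-4$. Discard the pairs with $h^0(p+2a)\ge2$ for some $a\in C$. They form a proper analytic subset, because a non-hyperelliptic curve of genus at least $4$ has finitely many pencils of degree $3$, each with finitely many ramified fibres.

A proper embedding gives forms $\omega=dx_3+i\,dx_3^*$ and $\theta=dG/G$ as in theorem \ref{thm cited}. The periods of $\omega$ are imaginary. Its $2g$ zeros are the zeros and poles of $G$, with the same multiplicities. I claim that the triples $(C,p,\omega)$ which arise lie in countably many manifolds of real dimension at most $6g-4$. By Sard's theorem, almost every $(C,p)$ then lies under only countably many triples. It therefore lies under none, as dilating the embedding rescales $\omega$.

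On a stratum of forms with $m$ distinct zeros, the $2g$ absolute periods and $m-1$ relative periods are local holomorphic coordinates \cite{Boi}. The locus where the absolute periods are imaginary has real dimension $2g+2m-2$. This proves the claim for $m<2g$.

Let $m=2g$. Fix a period chart, the residues of $\theta$, and its periods, which lie in $2\pi i\Z$. There are countably many such choices. They determine $\theta$, since the difference of two solutions is the differential of a function with at most one simple pole. So the existence of $\theta$ defines a complex analytic subset of the chart, on which $\theta$ varies holomorphically. It is enough to show that this subset contains no disc along which just one zero $a$ moves, the other periods being fixed. For then it has complex dimension at most $2g-2$ once the absolute periods are fixed, and $2g+2(2g-2)=6g-4$.

Write $\omega=d(z^2)$ near $a$. Moving $a$ replaces a small $z$-disc by a disc with coordinate $w$, where $w^2=z^2-t$, and leaves the rest of $(C,\omega)$ alone. Suppose $\theta_t$ exists for all small $t$. Put $G_t=\exp\int\theta_t$ and $k=\partial_t\log G_t|_{t=0}$. Outside the small disc, $k$ is holomorphic except for at most a simple pole at $p$. Inside, $G_t$ is $w^{\pm1}$ times a non-vanishing holomorphic function of $(w,t)$, so $k$ extends with $k=\mp\frac12z^{-2}+O(z^{-1})$. Thus $h^0(p+2a)\ge2$, which we excluded.
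\end{proof}

\begin{proof}[Proof of theorem \ref{thm no}]
Almost every $(C,p)$ satisfies the hypothesis of theorem \ref{thm main} and the conclusion of lemma \ref{lem generic}. For such a pair, the complements of discs shrinking to $p$ cannot all embed. The condition is open, because every pair near $(C,p)$ is obtained by changing the complex structure only inside $D$.
\end{proof}

\section{Proof of main theorem}

We treat in turn the cases where the Gauss maps have a non-constant limit, have a constant limit, and blow up. The first case is needed on every $\Sigma$, since it also describes the rescaled limits in the third.

\subsection{The Gauss map controls the metric}

\begin{lemma}\label{lem gradient}
Let $X$ be an embedding of the unit disc with $0<\kappa\le1$ and $|\nabla\log\kappa|\le1$. Then $|\nabla\log\lambda|(0)\lesssim1$.
\end{lemma}
\begin{proof}
Otherwise, apply (A1) to $|\nabla\log\lambda|$ and rescale. This gives a sequence of embeddings on $\C$, with $|\nabla\log\lambda_n|\le2$ on growing discs and $|\nabla\log\lambda_n|(0)=1$. On compact sets, $\kappa_n\to0$ and $\kappa_n/\kappa_n(0)\to1$. Write
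$$X_n=\op{Re}\int\big(\tfrac12(1-G_n^2),\ \tfrac i2(1+G_n^2),\ G_n\big)f_n\,d\zeta,$$
having rotated so that $G_n(0)=0$. Then $G_n'(0)\to0$ and $G_n/G_n'(0)\to\zeta$. The functions $f_n'/f_n$ converge to a bounded entire function, which is a constant of modulus one. After a similarity and a rotation of $\zeta$, we have $f_n\to e^\zeta$. So, up to translation,
$$\big(x_1-ix_2,\ x_3/|G_n'(0)|\big)\longrightarrow\big(\tfrac12e^\zeta,\ \op{Re}(c(\zeta-1)e^\zeta)\big),\qquad |c|=1 .$$
For $\zeta\in[0,2\pi i]$ and large $n$ there is a point near $\zeta+2\pi i$, depending continuously on $\zeta$, with the same horizontal projection. The rescaled difference of heights tends to $\op{Re}(2\pi ic\,e^\zeta)$, which changes sign. Hence $X_n$ is not injective.
\end{proof}

\begin{lemma}\label{lem box}
Let $X$ be a non-flat embedding of the unit disc with $\kappa\le1$, and put $\Lambda=1-\log\sup_{D(0,1/10)}\kappa$. Then the oscillation of $\log\lambda$ on $D(0,1/2)$ is $\lesssim\Lambda^2$. Also $-\log\sup_D\kappa\lesssim\Lambda$ for every disc $D\subset D(0,1/2)$ of radius $1/100$.
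\end{lemma}
\begin{proof}
Let $b$ be the Newtonian potential of $\kappa^2$, which is universally bounded in $C^1$. By \eqref{eq gauss}, $\log\lambda-b$ is harmonic, and $\kappa=|f|\exp(-b)$ with $f$ holomorphic and $|f|\lesssim1$. The second statement follows from the three circles theorem.

By the Poisson-Jensen formula, $f$ has $\lesssim\Lambda$ zeros $a_i$ in $D(0,0.9)$, and $|f'/f|\lesssim\Lambda+\sum|z-a_i|^{-1}$ on $D(0,0.8)$. Choose a circle about $0$, of radius between $0.6$ and $0.7$, at distance $\gtrsim1/\Lambda$ from the zeros. Then $|\nabla\log\kappa|\lesssim\Lambda^2$ on a neighbourhood of the circle of width comparable to $1/\Lambda$. Lemma \ref{lem gradient}, on discs of radius comparable to $\Lambda^{-2}$, gives $|\nabla\log\lambda|\lesssim\Lambda^2$ on the circle. Now apply the maximum principle to $\log\lambda-b$.
\end{proof}

In particular, suppose that the Gauss maps of a sequence of embeddings on $\Sigma$ have a non-constant limit. Then $\log\lambda_n$ has locally bounded oscillation. After translations and dilations, a subsequence converges smoothly to a non-flat conformal minimal immersion.

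\subsection{Non-flat limits}\label{sec nonflat}
Let $X_n$ be a sequence of embeddings on $\Sigma$. We consider two situations together. In the first, $\Omega=\Sigma$ and $\iota_n$ is the identity. In the second, $\Omega=\C$ and $\iota_n(\zeta)=z_n+c_n\zeta$ in a chart, where $z_n$ converges and $c_n\to0$.

\begin{proposition}\label{prop isolation}
Suppose $Y_n=X_n\circ\iota_n$ converges on compact sets to a non-flat immersion $Y$ of $\Omega$. Then $Y$ is a proper embedding. Moreover, for each ball $B\subset\R^3$ there is a core $K\subset\Omega$ such that, for every core $E\subset\Sigma$,
$$E\cap X_n^{-1}(B)\subset\iota_n(K)\quad\text{for large }n.$$
\end{proposition}

For a core $K\subset\Omega$, consider all subsequential limits of points $X_n(w_n)$, where $w_n\notin\iota_n(K)$ stays in some core of $\Sigma$. Let $L_K$ be the closure of this set, and let $L=\bigcap_KL_K$. The proposition amounts to saying that $Y$ is injective and $L$ is empty. We prove this in three lemmas.

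\begin{lemma}
$Y$ is injective, and $Y(\Omega)$ is disjoint from $L$.
\end{lemma}
\begin{proof}
Fix $z\in\Omega$, and let $J=\Delta+|\mathrm{II}|^2$ be the Jacobi operator of $Y$. As $Y$ is non-flat, a cutoff of small energy shows that some core $K$, with $z$ in its interior, is strictly unstable. Take its first Dirichlet eigenfunction, and add a small multiple of a function $\chi$ with $\chi<0$ and $J\chi>0$ along $\partial K$. This gives a smooth $\psi$ with
$$J\psi>0\text{ on }K,\qquad\psi<0\text{ on }\partial K,\qquad\psi(z)>0 .$$
Choose $a>0$ so that $(\Delta+V)\psi\ge3a$ on $Y_n$ for large $n$, where $V=|\mathrm{II}_n|^2-a$. The constants below depend on $Y$ and $\psi$, but not on $n$.

For small $h_0$, the map $\Phi_n(x,h)=Y_n(x)+h\nu_n(x)$ is a local diffeomorphism of bounded multiplicity on $K\times[-h_0,h_0]$. Let
$$T=\{(w,x,h)\mid X_n(w)=\Phi_n(x,h),\ x\in\op{int}K,\ 0<h<h_0\}.$$
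This is a minimal surface, mapping to $\Sigma$ by a local isomorphism of bounded multiplicity. With $\vartheta=|\nabla^Th|$, we have on $T$
$$\Delta h=-|\mathrm{II}_n|^2h+O(h^2+\vartheta^2),\qquad\Delta\psi=\Delta_{Y_n}\psi+O(h+\vartheta).$$
Put $\til h=h-bh^2$ and $\til\psi=\psi+bh^2$. Taking $b$ large and then $h_0$ small, we get
$$\til h>0,\qquad(\Delta+V)\til h\le0,\qquad(\Delta+V)\til\psi\ge a.$$
Let $u=(\til\psi-b'\til h)^+$, with $b'$ so large that $u$ vanishes for $h\ge h_0/2$ and near $\partial K$.

Let $q$ be a cutoff on $\Sigma$. Then $qu$ has compact support in $T$, because for fixed large $n$ the injectivity of $X_n$ keeps $h$ away from $0$ over the support of $q$. The positive supersolution $\til h$ gives $\int V(qu)^2\le\int|\nabla(qu)|^2$. Integrating by parts,
\begin{equation}\label{eq small area}
a\int_Tq^2u\le\int_Tu^2|\nabla q|^2=O(\mc E(q)).
\end{equation}
The same holds with $\nu_n$ reversed.

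Choose $\rho$ so small that $Y(K)$ leaves the closed ball $\overline B(Y(z),2\rho)$, and $\Phi_n$ has an inverse branch on this ball, with values near $(z,0)$. We can arrange that $u\ge\psi(z)/2$ there, on both sides of $h=0$. Let $E$ be a core containing the sets $\iota_n(K)$. I claim that for large $n$, every $w\in E$ with $X_n(w)\in B(Y(z),\rho)$ has $h=0$ in this branch. Since $X_n$ is injective and $\rho$ does not depend on $E$, this proves both statements.

Suppose that $h\ne0$ at $w$, say $h>0$. Fix a core $E'$ with $E$ in its interior. Let $U$ be the component containing $w$ of $\{|X_n-X_n(w)|<\rho\}\subset E'$. It lifts to $T$, so its area is $O(\mc E(q))$ for any cutoff equal to $1$ on $E'$, once $n$ is large. It remains to bound this area below, independently of $q$.

If the corresponding component for $\rho/2$ misses $\partial E'$, the monotonicity formula gives area at least $\pi\rho^2/4$. Otherwise, extend $1-|X_n-X_n(w)|/\rho$ by zero outside $U$. This function is at least $1/2$ on a continuum joining $E$ to $\partial E'$. It vanishes on another such continuum, by the maximum principle for $|X_n-X_n(w)|$. By (A2) its energy is bounded below, and this energy is at most $\op{area}(U)/\rho^2$.
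\end{proof}

The next lemma says that $L$ is a $(2,0)$-set in the sense of White \cite{Wh}.

\begin{lemma}\label{lem viscosity}
If the restriction to $L$ of a smooth function $\phi$ has a local maximum at $x$, then the two smallest eigenvalues of $\op{Hess}\phi(x)$ have non-positive sum.
\end{lemma}
\begin{proof}
Suppose not. We may assume that the maximum is strict, and that the sum is positive on a closed ball $B$ about $x$. There are $m<\phi(x)$ and a core $K$ such that $\phi<m$ on $L_K\cap\partial B$. A non-constant harmonic map on $\Omega$ is unbounded, so we may assume $Y(K)\not\subset B$.

Let $v_n=(\phi\circ X_n-m)^+$ on $X_n^{-1}(B)$, and $v_n=0$ elsewhere. These functions are uniformly bounded. For any core $E'$ and large $n$, $v_n$ is subharmonic on $E'\setminus\iota_n(K)$. By the maximum principle for $|X_n-x|$, it vanishes on a continuum joining $\iota_n(K)$ to $\partial E'$.

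Given $\eps>0$, take $K'$ such that the annulus $K'\setminus K$ has large modulus. Given a large core $E$, take $E'$ such that $E'\setminus E$ has large modulus. By (A3), $v_n\le\eps$ on the middle circles of $\iota_n(K'\setminus K)$ and $E'\setminus E$, and hence on $E\setminus\iota_n(K')$. As $K'$ does not depend on $E$, and $x\in L_{K'}$, we get $\phi(x)\le m+\eps$. This is false for small $\eps$.
\end{proof}

The third lemma uses the superharmonicity of the square root of the distance. For a pair of minimal surfaces this is in \cite{CM26}; see \cite{Neel,BJP} for earlier arguments of the same kind.

\begin{lemma}
$L$ is empty.
\end{lemma}
\begin{proof}
Otherwise $d=\op{dist}(Y(\cdot),L)$ is a positive function on $\Omega$. Suppose a smooth function $\varrho\le d$ equals $d$ at $z$. Let $x\in L$ be a nearest point to $Y(z)$, and write $Y(z)-x=d\,v$ with $|v|=1$. If $\alpha\in[0,\pi/2]$ is the angle between $v^\perp$ and the tangent plane at $z$, then $|\nabla\varrho|(z)=\sin\alpha$ in the induced metric.

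Let $O$ be the projection to $v^\perp$ followed by the rotation through $\alpha$ onto the tangent plane. Put $P(x')=\exp_z(t\,O(x'-x))$, where $t=2/(1+\cos\alpha)$. On $L$, the function
$$\phi(x')=\varrho(P(x'))-|Y(P(x'))-x'|$$
has a local maximum at $x$, and $\nabla\phi(x)=v$. Applying lemma \ref{lem viscosity} to $\exp(b\phi)$ with $b$ large shows that $\op{Hess}\phi(x)$ has non-positive trace on $v^\perp$. As $Y$ is minimal, this reads
$$t^2\Delta\varrho\le\frac{(t-1)^2+(t\cos\alpha-1)^2}{d}.$$
Thus $\Delta\varrho\le(1-\cos\alpha)^2/2d\le|\nabla\varrho|^2/2\varrho$ at $z$, that is, $\Delta\sqrt\varrho\le0$. Hence $\sqrt d$ is a positive superharmonic function on $\Omega$, and so is constant.

The same argument applies to the translate $L+dv/2$, whose distance from $Y(z')$ is therefore $d/2$ for all $z'$. By the equality case of the triangle inequality, $Y(z')-dv\in L$. Then $Y(z')$ is a nearest point of $Y(\Omega)$ to this point of $L$, so $v$ is normal at $z'$. This makes $Y$ flat.
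\end{proof}

Proposition \ref{prop isolation} is now proved. Combining it with lemma \ref{lem box} and theorem \ref{thm cited}(1), we get the first part of the following. The second part follows by applying (A1) to $\kappa_n$, as the helicoid has infinite total curvature.

\begin{corollary}\label{cor limits}
If the Gauss maps of a sequence of embeddings on $\Sigma$ have a non-constant limit, then after translations and dilations a subsequence converges to a proper embedding. When $\Sigma=\C$ this is a helicoid.

If $\sup\kappa_n\to\infty$ on every neighbourhood of a point, then $\int\kappa_n^2\to\infty$ on every neighbourhood of that point.
\end{corollary}

\subsection{Flat limits}

\begin{proposition}\label{prop flat}
Let $C$ be as in theorem \ref{thm main}. The Gauss maps of a sequence of embeddings on $\Sigma$ cannot converge to a constant.
\end{proposition}
\begin{proof}
Suppose $\nu_n\to e$, and take $e$ as the vertical. By a diagonal argument we can choose cores $K_n\subset E_n$ exhausting $\Sigma$, and cutoffs $q_n$ equal to $1$ on $K_n$ and supported in $\op{int}E_n$, such that $\mc E(q_n)\to0$ and $\sup_{E_n}|\nu_n-e|\to0$. Order each fibre of $F_n|_{E_n}$ by height.

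The next sheet above a point may end abruptly, so we replace it by a weighted family of sheets. Let $P$ be the surface of pairs $(z,z')$, where $z\in\op{int}K_n$, and either $z'\in\op{int}E_n$ lies above $z$ in its fibre or $z'=\infty$. Put $\varphi=\frac\pi2q_n$ and $\varphi(\infty)=\frac\pi2$, and define a smooth function on $P$ by
$$\xi(z,z')=\sin\varphi(z')\prod_{z<w<z'}\cos\varphi(w).$$
For fixed $z$, these numbers are the components of a unit vector written in spherical coordinates. Regarding all sheets locally as functions of $z$, we therefore have
$$\sum_{z'}\xi^2=1,\qquad\sum_{z'}|d\xi|^2=\sum_{w>z}|d\varphi(w)|^2\prod_{z<w'<w}\cos^2\varphi(w').$$
Since $\cos\varphi=0$ on $K_n$, a given $w$ contributes to the last sum only when $z$ is the highest point of $K_n$ below it. Hence
\begin{equation}\label{eq xi}
\int_P|d\xi|^2\lesssim\mc E(q_n)\longrightarrow0 .
\end{equation}
For the same reason, the maps $(z,z')\mapsto z'$ and $(z,\infty)\mapsto F_n(z)$ embed $\{\xi>0\}$ in $C\amalg\C$. So this surface has total genus at most $g$.

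We now show that one sheet carries nearly all the weight. The count is in the spirit of Ahlfors' theory of covering surfaces \cite{Ahl}. By a \emph{rose} I mean a union of $2g$ smooth simple closed curves in $\Sigma$, meeting transversally at one vertex and nowhere else, whose complement in $C$ is a disc. Average over small perturbations of a fixed rose, using \eqref{eq xi} and Cauchy-Schwarz. This gives roses $\mc G_n$ such that the total variation of $\xi^2$, on the part of $P$ lying over $\mc G_n$, tends to zero.

For $0<t<1$ form a ribbon graph as follows. Its vertices are the lifts of the vertex of $\mc G_n$ to $\{\xi^2>t\}$, and its edges are the lifts of loops which stay in this set. Suppose it has $V_t\ge1$ vertices, and that $m_t$ of the $4gV_t$ possible half-edges are missing. Following a missing half-edge leads to a point where $\xi^2=t$, and each such point is reached at most twice. So $\int_0^1m_t\,dt\to0$.

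The graph has $2gV_t-m_t/2$ edges. A boundary cycle which passes no missing half-edge covers the boundary cycle of $\mc G_n$, so has length at least $4g$. There are at most $V_t$ of these, and at most $m_t$ others. As the total genus is at most $g$,
$$2-2g\le V_t-(2gV_t-m_t/2)+(V_t+m_t),$$
which gives $V_t-1\le m_t$. Let $\mu(z)=\max_{z'}\xi^2(z,z')$. At the vertex, $1-\mu=\int_0^1(V_t-1)^+dt\to0$. It follows that $\mu\to1$ uniformly on $\mc G_n$.

Where $\mu>1/2$, the maximum is attained at a unique point $S_n(z)$, depending continuously on $z$. It is not $\infty$ along $\mc G_n$, since a neighbourhood of a rose is not planar. Let $\eta_n$ be $(2\mu-1)^+$ where $S_n\ne\infty$ and zero elsewhere, multiplied by a cutoff supported in $\op{int}K_n$. We take these cutoffs to equal $1$ on growing cores and to have energy tending to zero. By \eqref{eq xi}, $\mc E(\eta_n)\to0$. On $\{\eta_n>0\}$ the map $S_n$ is injective and orientation preserving, with dilatation tending to $1$.

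Lemma \ref{lem limit} gives a holomorphic map $\tau:C\to C$, and a fixed rose on which $\eta_n\to1$ and $S_n\to\tau$ uniformly. Since $S_n$ embeds a neighbourhood of this rose, it preserves intersection numbers, and $\tau$ is not constant. So $\tau$ is an automorphism, and hence the identity.

Let $\gamma,\gamma'$ be two loops of this rose, and let $n$ be large. The vertical segments from $X_n(z)$ to $X_n(S_nz)$, for $z\in\gamma$, form an annulus. As $S_n\gamma$ is homotopic to $\gamma$ in $K_n$, we can close up this annulus inside $X_n(K_n)$ to get a $2$-cycle in $\R^3$. Now raise $X_n(\gamma')$ by less than the smallest vertical gap in $X_n(K_n)$. The raised loop misses $X_n(K_n)$. No point of $K_n$ lies strictly between $z$ and $S_nz$, so the raised loop meets the annulus only above the point $\gamma\cap\gamma'$, and it does so transversally. A loop and a $2$-cycle in $\R^3$ cannot have odd intersection number.
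\end{proof}

\subsection{Columns}
Fix a vertical $e$. We call a sequence of embeddings \emph{columnar} on an open set $U$, with direction $e$, if the following holds. Suppose that, along a subsequence, $z_n$ converges in $U$ and $\sigma_n(z_n)$ is bounded away from zero. Then along a further subsequence we can write $z_n=y_n+c_n\zeta_n$, with $c_n\to0$ and $\zeta_n$ bounded, in such a way that
$$A_nX_n(y_n+c_n\zeta)\longrightarrow H(\zeta)$$
on compact sets. Here the $A_n$ are similarities taking vertical lines to vertical lines. Let $\Gamma_n=\{\nu_n\cdot e=0\}$.

\begin{proposition}\label{prop reflection}
Let $X_n$ be columnar on $\Sigma$, and suppose that some core meets every $\Gamma_n$. After passing to a subsequence, there is an anti-holomorphic involution $\tau$ of $C$ with the following properties.
\begin{enumerate}
\item $\tau$ fixes $p$, and $\sigma_n\to0$ locally uniformly off the fixed set of $\tau$.
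\item For almost every circle $\gamma$ off the fixed set, a further subsequence has maps $S_n:\gamma\to\Sigma$ converging uniformly to $\tau$, with $F_n\circ S_n=F_n$. The signs of $\nu_n\cdot e$ at $z$ and $S_nz$ are opposite.
\end{enumerate}
\end{proposition}
\begin{proof}
Measure distances, $\lambda$ and $\kappa$ using a fixed conformal metric on $C$. Take cores $E_0\subset E$, a cutoff $q_0$ supported in $\op{int}E_0$, and a cutoff $q$ equal to $1$ on $E_0$ and supported in $\op{int}E$. For now these are fixed, and $n$ is large.

For $y\in\Gamma_n\cap E$ put $s(y)=1/\kappa(y)$ and $\rho(y)=\lambda(y)/\kappa(y)$. For any fixed $R$, the following hold uniformly in $y$ as $n\to\infty$. The scale $s(y)$ tends to zero. On $D(y,Rs(y))$, the map $X_n$ approaches a vertical helicoid, dilated by $\rho(y)$. By proposition \ref{prop isolation}, the ball $B(X_n(y),R\rho(y))$ meets $X_n(E)$ only in this helicoid.

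For fixed $\eps$, the set $\{\sigma\ge\eps\}$ has density $O(1/R)$ in these discs. By Vitali's covering lemma, its area in any core tends to zero.

\emph{Weights.} Give each point $X_n(w)$, $w\in E$, the weight $q(w)$. To deal with the folds of $F_n$ we add some artificial sheets. Choose a maximal disjoint family of discs $D(y_j,s_j/10)$, with $y_j\in\Gamma_n\cap E$, $s_j=s(y_j)$ and $\rho_j=\rho(y_j)$. They lie in $\{\sigma\ge1/2\}$, so $\sum s_j^2\to0$. The $j$'th \emph{cap} is the closed horizontal disc of radius $4\rho_j$ about $X_n(y_j)$. At distance $r$ from its centre, give it the weight
$$q(y_j)+bs_j(3-r/\rho_j),\qquad b=1+4\max|dq|.$$
The total energy of these functions tends to zero. The model helicoid shows two things.
\begin{enumerate}
\item[(i)] A point $w\in\op{supp}q$ with $\sigma\ge1/2$ is within $2s_j$ of some $y_j$, and its vertical line meets that cap at $r<2\rho_j$. The weight there exceeds $q(w)$.
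\item[(ii)] The vertical line through a point on the rim of a cap contains $X_n(w)$ for some $w$ within $3s_j$ of $y_j$. The weight on the rim is less than $q(w)$. If $w\notin E$, it is therefore negative.
\end{enumerate}
In each case both points lie in $B_j=B(X_n(y_j),6\rho_j)$. All points of $X_n(E)$ in $B_j$ have $\sigma>1/9$.

\emph{Facing sheets.} Say that $z,z'\in\op{int}E_0$ \emph{face} each other if they lie on the same vertical line, both have $\sigma<1/9$, and $\nu\cdot e$ is positive at the lower and negative at the upper. Let $N(z,z')$ be the maximum of $0$ and of all weights on the open segment between them.

The ends of this segment lie in no $B_j$, so if it meets $B_j$ it contains a whole chord of $B_j$. By (i) and (ii), steep points of $\op{supp}q$ and rims of caps never realise the maximum. Thus $N$ is locally the maximum of $0$ and finitely many Lipschitz functions, each the weight on a cap or on a sheet with $\sigma<1/2$.

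If $N(z,z')<1$, then no point of $E_0$ lies between $z$ and $z'$. In this case $z'$ is determined by $z$, and we put
$$S_n(z)=z',\qquad\eta_n(z)=q_0(z)\,q_0(z')\,(1-N(z,z')).$$
Put $\eta_n=0$ if there is no such $z'$. The map $S_n$ is an orientation reversing involution of bounded dilatation, and the open segments of different unordered pairs are disjoint. Consequently $\mc E(S_n)\lesssim\op{area}(C)$, the energy of $q_0\circ S_n$ is $\lesssim\mc E(q_0)$, and that of $N(z,S_nz)$ is $\lesssim\mc E(q)+o(1)$.

Suppose $z\in\op{supp}q_0$ and $\eps\le\sigma(z)<1/9$, with $\eps$ fixed. Then $z$ lies on a model helicoid, of size $\rho$ say, and we let $z'$ be the next point of that helicoid in the direction given by the sign of $\nu\cdot e$. No point of $E$ lies between them. Nor does any cap. For the segment has length $(\pi+o(1))\rho$, and would contain a chord of $B_j$ of length at least $8\rho_j$; but $y_j$ would lie on the same helicoid, so that $\rho_j/\rho\to1$. Thus $S_n$ is given here by the model, and $N=0$. In particular $\sigma(S_nz)=\sigma(z)+o(1)$ and $|dS_n|\to1$. By symmetry, the restriction $\sigma(z')<1/9$ causes no discontinuity, and $\eta_n$ is Lipschitz on $\{\sigma\le1/10\}$.

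\emph{The limit.} Modify $S_n$ on $\{\sigma\ge1/20\}\cap\op{supp}q_0$. Make it the identity where $\sigma\ge1/10$, and interpolate along short geodesics, linearly in $\sigma$, in between. On this set put $\eta_n(z)=q_0(z)q_0(S_nz)$. The derivatives there are bounded, and the area tends to zero. So $S_n$ still has bounded energy, and
$$\limsup\mc E(\eta_n)\lesssim\mc E(q_0)+\mc E(q).$$
Also $\int|\partial S_n|^2\to0$ over $\{\eta_n>0\}$. Indeed, $|\partial S_n|\lesssim\eps^2|dS_n|$ where $\sigma\le\eps$ at both $z$ and $S_nz$. Elsewhere $dS_n$ is bounded and the area tends to zero.

Height is strictly monotone along the curve $\Gamma_n\cap E$, so this curve has no closed component. It therefore contains an arc from the given core to $\partial E$. On $\Gamma_n\cap\{q_0=1\}$ we have $\eta_n=1$ and $S_n=\op{id}$. Now let $q_0$ and $q$ vary slowly with $n$, so that they equal $1$ on growing cores and their energies tend to zero. Lemma \ref{lem limit} gives an anti-holomorphic map $\tau:C\to C$.

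Let $y\in\Sigma$ be a subsequential limit of points of $\Gamma_n$. Small circles about $y$ meet $\Gamma_n$, so almost all of them contain a fixed point of $\tau$. Hence $\tau$ fixes $y$, and $\tau^2$ is the identity. Such points $y$ accumulate at $p$, and include all limits of points where $\sigma_n\ge\eps$. This proves (1), and then (2) follows from lemma \ref{lem limit}.
\end{proof}

\subsection{Blow-up is columnar}
Near a point where the Gauss maps blow up, some rescaling converges to a helicoid. We need more than this: all the steep parts must be helicoids, and their axes must be parallel. We prove it by an induction on scales.

Let $X$ be an embedding of a plane domain. Say that $X$ is \emph{$\delta$-ordered} on a subset if there is a vertical $e$ for which every point $z$ of the subset satisfies one of the following.
\begin{enumerate}
\item $\sigma(z)<\delta$.
\item $z=y+c\zeta_0$ with $|\zeta_0|<\delta^{-1/2}$, where $|AX(y+c\zeta)-H(\zeta)|<\delta$ for all $|\zeta|\le1/\delta$. Here $A$ is a similarity taking vertical lines to vertical lines.
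\end{enumerate}
As before, let $\Gamma=\{\nu\cdot e=0\}$. For non-flat $X$, let $r(z)$ be the largest $r$ such that $X$ is defined and $\kappa\le1/r$ on $D(z,r)$. This is a $1$-Lipschitz function. Put
$$\Lambda(z)=1-\log\Big(r(z)\sup_{D(z,r(z)/10)}\kappa\Big).$$
By lemma \ref{lem box}, whenever $|z'-z|\le r(z)/10$ we have
\begin{equation}\label{eq harnack}
\Lambda(z')\lesssim\Lambda(z),\qquad|\log\lambda(z')-\log\lambda(z)|\lesssim\Lambda(z)^2 .
\end{equation}

\begin{lemma}\label{lem sides}
There are $t_0>0$ and $M$ such that the following holds for all small $\delta$. Let $X$ be $\delta$-ordered on $D(y,1)$, with $y\in\Gamma$, and let $0<t\le t_0$. Then there is a line $\ell$ through $y$ such that the set
$$W(y,t)=\{z\mid|z-y|\le10t,\ \op{dist}(z,\ell)\ge t/10\}$$
has these properties.
\begin{enumerate}
\item $r\ge t/M$ on $W(y,t)$.
\item $\nu\cdot e$ is positive on one component $W^+(y,t)$, and negative on the other, $W^-(y,t)$.
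\item If $|x-y|=t$ and $\op{dist}(x,\ell)\ge t/2$, then $\lambda(x)\le M\max_{W^\pm(y,t)}\lambda$ for both signs.
\end{enumerate}
\end{lemma}
\begin{proof}
Take counterexamples with $\delta_n,t_n\to0$ and $M_n\to\infty$. Rescale so that $y=0$ and $t=1$, and rotate so that the verticals agree. This gives a sequence of embeddings on $\C$. At a point with $\sigma\ge\eps$, the real part of $\zeta_0$ is bounded, and by the screw symmetry of $H$ we may take $\zeta_0$ to be bounded.

Suppose that for some bounded sequence of such points, $|c_n|$ is bounded below. Then the helicoid model holds on every fixed disc, on which $\zeta$ is bounded. In particular, $\nu\cdot e$ is $C^1$ close to $\pm\tanh\op{Re}\zeta$ as a function of $\zeta$. Taking $\ell$ to be the line through $0$ on which $\op{Re}\zeta$ is constant, we get all three properties with $M$ bounded.

Otherwise the sequence is columnar. The involution of proposition \ref{prop reflection} fixes $0$ and $\infty$, so it is the reflection in a line $\ell$ through $0$. The Gauss maps tend to $e$ on one side of $\ell$ and to $-e$ on the other, which gives (1) and (2). For (3), take a circle in the interior of $W^-$ which surrounds all the relevant points $x$ on that side, and to which proposition \ref{prop reflection}(2) applies. The oscillation of $F_n$ on this circle is $\lesssim\max_{W^+}\lambda$. As $F_n$ is harmonic and $\lambda\le|dF_n|$, we get $\lambda(x)\lesssim\max_{W^+}\lambda$. The other side is the same. In either case we have a contradiction.
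\end{proof}

From now on, fix such a small $\delta$, and let $t_1=\min(t_0,1)/100$. Suppose $X$ is $\delta$-ordered on $D(0,2)$. Write $\Lambda^\pm(y,t)$ for the maximum of $\Lambda$ on $W^\pm(y,t)$. By \eqref{eq harnack} and lemma \ref{lem sides}(1), $\Lambda$ is comparable to $\Lambda^\pm(y,t)$ throughout this set. Moreover, on this set,
\begin{equation}\label{eq osc}
\op{osc}\log\lambda\lesssim(\Lambda^\pm)^2,\qquad\op{osc}\nu\lesssim\exp(-c_0\Lambda^\pm),
\end{equation}
with $c_0>0$ universal. If $t\le t'\le2t$ and $|y-y'|\le2t$, then $W^+(y,t)$ meets $W(y',t')$, and so meets $W^+(y',t')$ by lemma \ref{lem sides}(2). The same holds for $W^-$. Thus we can chain these sets together, and $\Lambda^\pm$ changes by a bounded factor at each step.

\begin{lemma}\label{lem curvature}
For $y\in\Gamma\cap D(0,1/2)$, $t\le t_1$, and either sign,
$$\int_{D(y,t)}\kappa^2\lesssim\Lambda^\pm(y,t)^2 .$$
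\end{lemma}
\begin{proof}
We use an argument of Domar's type \cite{Dom}. Take the sign $+$, choose $x_0\in W^+(y,t)\cap D(y,t)$, and put $u=\log\lambda-\log\lambda(x_0)$.

Let $x\in D(y,2t)\setminus\Gamma$. Let $y'$ be a nearest point of $\Gamma$, at distance $d=d(x)$. Then $x$ is at distance at least $d/2$ from the line defining $W(y',d)$, since otherwise lemma \ref{lem sides}(2) would give a nearer point of $\Gamma$. So lemma \ref{lem sides}(3) applies to $x$. Join $W^+(y',d)$ to $W^+(y,t)$ by a chain of length $\log_2(t/d)+O(1)$, passing through scale $4t$. By \eqref{eq osc}, for a universal $m$,
$$u(x)\lesssim\Lambda^+(y,t)^2\,(2t/d(x))^m .$$

By lemma \ref{lem sides}(2), every disc of radius $t'\le t$ centred on $\Gamma\cap D(0,1)$ contains a disc of radius $t'/4$ missing $\Gamma$. It follows that the mean of $(t/d)^\alpha$ over $D(y,2t)$ is bounded, for some universal $\alpha>0$. Applying (A4) to $u^+$ with exponent $\alpha/m$, we get $u\lesssim\Lambda^+(y,t)^2$ on $D(y,3t/2)$. Since $u(x_0)=0$ and $\Delta u=\kappa^2$, Green's formula finishes the proof.
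\end{proof}

\begin{lemma}\label{lem local}
Let $X_n$ be $\delta$-ordered on $D(0,2)$, and suppose that $\sup\kappa_n\to\infty$ on every neighbourhood of $0$. Then a subsequence is columnar on $D(0,t_1/8)$, with some direction.
\end{lemma}
\begin{proof}
Define $\Gamma_n$ using the vertical for which $X_n$ is $\delta$-ordered. By Montel's theorem, $\Gamma_n$ contains points tending to $0$. For $y\in\Gamma_n$ put $s=s(y)=1/\kappa(y)$. The model helicoid shows that $\kappa$ is comparable to $1/s$ on $D(y,s)$. Let $y\in\Gamma_n\cap D(0,t_1/2)$. Then $s<t_1$ for large $n$, because $\kappa_n$ blows up at $0$. The model also gives $\Lambda^\pm(y,s)\lesssim1$. Chaining and lemma \ref{lem curvature} give, for a universal $m$,
$$\int_{D(y,t)}\kappa_n^2\lesssim(t/s)^m,\qquad s\le t\le t_1 .$$
We use this twice, with corollary \ref{cor limits}. Taking $t=t_1$ shows that $s(y)\to0$ uniformly. Taking $t=Rs$ shows that the Gauss maps, rescaled by $s(y_n)$ about any such points $y_n$, form a normal family on $\C$. So the rescaled embeddings subconverge to a helicoid.

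It remains to compare the axes. For $s\le t\le t_1$, the circle of radius $3t/4$ about $y$ meets both $W^\pm(y,t)$, so it contains a point $y'\in\Gamma_n$. We have $s(y')\lesssim t$, because if $s(y')>t$ then $s(y')$ is comparable to $s(y)$. Thus $\int\kappa_n^2\gtrsim1$ on the annulus $t/2<|z-y|<t$. Summing over dyadic annuli, lemma \ref{lem curvature} gives
$$\Lambda^\pm(y,t)^2\gtrsim\log(t/s).$$
Now $\sum_j\exp(-c\sqrt j)$ converges for every $c>0$. By \eqref{eq osc}, the oscillation of $\nu_n$ on $\bigcup_{Rs\le t\le t_1}W^+(y,t)$ is therefore small when $R$ is large, uniformly in $n$ and $y$. The sets $W^+(y,t_1)$ meet each other as $y$ varies. The same is true for $W^-$.

So, along a subsequence, there are unit vectors $e^\pm$ such that $\nu_n\to e^\pm$ on $W^\pm(y_n,t_n)$ whenever $t_n/s(y_n)\to\infty$. Far from the axis of a helicoid, the normal is nearly parallel to the axis. Hence every limiting helicoid has its axis parallel to both $e^+$ and $e^-$.

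Finally, suppose $z_n\in D(0,t_1/8)$ and $|\nu_n(z_n)\times e^+|\ge\eps$. Let $y_n$ be a nearest point of $\Gamma_n$. Either $z_n=y_n$ or $z_n\in W(y_n,|z_n-y_n|)$, so $|z_n-y_n|/s(y_n)$ is bounded. Thus the sequence is columnar with direction $e^+$.
\end{proof}

Given a sequence of embeddings on $\Sigma$, a diagonal argument gives a subsequence and a closed set $Z$ with two properties. The Gauss maps converge locally uniformly off $Z$, and $\sup\kappa_n\to\infty$ on every neighbourhood of every point of $Z$. We call $Z$ the \emph{blow-up set}.

\begin{proposition}\label{prop columnar}
If $Z$ is not empty, then a subsequence is columnar on $\Sigma$.
\end{proposition}
\begin{proof}
Assume first that every point has a coordinate neighbourhood on which $X_n$ is $\delta$-ordered for large $n$. By lemma \ref{lem local} and a diagonal argument, $Z$ is covered by open sets on which the sequence is columnar. On each of them, the limit of the Gauss maps off $Z$ is parallel to the direction. Every component of $\Sigma\setminus Z$ meets one of these sets, so the limit is constant on the component, and the sequence is columnar there too.

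Where two of these open sets overlap, their directions agree up to sign. At a point outside $Z$, both are given by the limiting normal. At a point of $Z$, both are given by the axis of a limiting helicoid. As $\Sigma$ is connected, the proposition follows under our assumption.

We now prove that the assumption always holds. In a chart, let $\ell_n(z)$ be the supremum of the radii of discs about $z$ on which $X_n$ is $\delta$-ordered. This function is positive and continuous. If it is not locally bounded below uniformly in $n$, apply (A1) to $1/\ell_n$ and rescale. We get a sequence of embeddings on $\C$ which satisfies the assumption, but is not $\delta$-ordered on $D(0,2)$.

By what we have just proved, and corollary \ref{cor limits}, a subsequence is columnar, or converges to a helicoid, or has Gauss maps tending to a constant. In each case it is $\delta$-ordered on $D(0,2)$ for large $n$, because the part of $H$ where $\sigma\ge\delta$ has $|x|\le\log(2/\delta)<\delta^{-1/2}$. This is a contradiction.
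\end{proof}

\begin{proof}[Proof of theorem \ref{thm main}]
Pass to a subsequence with blow-up set $Z$. Suppose that $Z$ is not empty. By proposition \ref{prop columnar} we may assume that the sequence is columnar, and by Montel's theorem $\Gamma_n$ passes near any point of $Z$. Proposition \ref{prop reflection} then gives an anti-holomorphic involution of $C$, contrary to hypothesis.

So the Gauss maps converge on all of $\Sigma$. The limit is not constant, by proposition \ref{prop flat}, and corollary \ref{cor limits} gives the theorem.
\end{proof}

\section{Appendix: analytic facts}

\subsection{Standard estimates}
We have used the following.
\begin{enumerate}
\item[(A1)] Let $f_n\ge0$ be continuous functions on a disc, with $f_n(z_n)\to\infty$ for points $z_n$ converging in the disc. Then there are points $w_n$ with the same limit, and $R_n\to\infty$, such that $R_n/f_n(w_n)\to0$ and $f_n\le2f_n(w_n)$ on $D(w_n,R_n/f_n(w_n))$. This is the point selection behind Zalcman's lemma \cite{Zal}.
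\item[(A2)] Fix a compact connected Riemannian surface, possibly with boundary, and $t>0$. If a Lipschitz function $u$ is at least $a$ on a continuum of diameter at least $t$, then its mean is at least $a-O(\mc E(u)^{1/2})$. This is the Poincar\'e inequality, together with the lower bound for the capacity of a continuum.
\item[(A3)] Let $0\le v\le1$ be subharmonic on an annulus, and zero on a continuum joining the two boundary circles. Then the maximum of $v$ on the middle circle tends to zero, uniformly, as the modulus tends to infinity. This follows from Beurling's projection theorem.
\item[(A4)] If $v\ge0$ is subharmonic and $\beta>0$, then $v^\beta$ at the centre of a disc is bounded by its mean over the disc, times a constant depending only on $\beta$. This is the Hardy-Littlewood inequality; the proof in \cite{FS} for harmonic functions uses only the sub-mean value property.
\end{enumerate}

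\subsection{Limits of maps defined off a set of small capacity}
Below, ``almost every curve'' refers to a smooth family of curves whose evaluation map is a submersion. Roses are treated in the same way.

\begin{lemma}\label{lem limit}
Let $\eta_n:C\to[0,1]$ be Lipschitz, with $\mc E(\eta_n)\to0$. Suppose $\eta_n\to1$ uniformly on continua whose diameters are bounded below. Let $S_n:\{\eta_n>0\}\to C$ be locally Lipschitz maps of bounded energy, with $\int|\overline\partial S_n|^2\to0$.

After passing to a subsequence, there is a holomorphic map $\tau:C\to C$ with the following property. Given any subsequence, for almost every curve there is a further subsequence along which $\eta_n\to1$ and $S_n\to\tau$ uniformly on the curve. The same holds with $\partial$ in place of $\overline\partial$, and $\tau$ anti-holomorphic.
\end{lemma}
\begin{proof}
By (A2), $\eta_n\to1$ in $W^{1,2}$. Embed $C$ smoothly in a Euclidean space. The maps $\eta_nS_n$, extended by zero, are bounded in $W^{1,2}$. A subsequence converges weakly, in $L^2$, and almost everywhere, to a map $\tau$ with values in $C$. Then $S_n\to\tau$ almost everywhere, and $\eta_n\,dS_n\to d\tau$ weakly.

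The Cauchy-Riemann equation is linear in the derivative, with bounded coefficients depending continuously on the value. So $\tau$ satisfies it weakly. The composition of $\tau$ with any meromorphic function is then a weakly harmonic map to the sphere, and is smooth by H\'elein's theorem \cite{Hel}. Hence $\tau$ is holomorphic.

By Fubini's theorem and Fatou's lemma, on almost every curve a further subsequence of $(\eta_n,\eta_nS_n)$ is bounded in $W^{1,2}$ and converges to $(1,\tau)$ in $L^2$. It therefore converges uniformly.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ahl} L.~Ahlfors, \emph{Zur Theorie der \"Uberlagerungsfl\"achen}, Acta Math. \textbf{65} (1935).

\bibitem{AFL} A.~Alarc\'on, F.~Forstneri\v c and F.~J.~L\'opez, \emph{Embedded minimal surfaces in $\R^n$}, Math. Z. \textbf{283} (2016).

\bibitem{AL} A.~Alarc\'on and F.~J.~L\'opez, \emph{Minimal surfaces in $\R^3$ properly projecting into $\R^2$}, J. Differential Geom. \textbf{90} (2012).

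\bibitem{BB} J.~Bernstein and C.~Breiner, \emph{Conformal structure of minimal surfaces with finite topology}, Comment. Math. Helv. \textbf{86} (2011).

\bibitem{BJP} G.~P.~Bessa, L.~P.~Jorge and L.~Pessoa, \emph{Stochastic half-space theorems for minimal surfaces and $H$-surfaces of $\R^3$}, arXiv:2104.01675.

\bibitem{Boi} C.~Boissy, \emph{Connected components of the strata of the moduli space of meromorphic differentials}, Comment. Math. Helv. \textbf{90} (2015).

\bibitem{CM04} T.~H.~Colding and W.~P.~Minicozzi II, \emph{The space of embedded minimal surfaces of fixed genus in a 3-manifold IV; Locally simply connected}, Ann. of Math. \textbf{160} (2004).

\bibitem{CM08} T.~H.~Colding and W.~P.~Minicozzi II, \emph{The Calabi-Yau conjectures for embedded surfaces}, Ann. of Math. \textbf{167} (2008).

\bibitem{CM26} T.~H.~Colding and W.~P.~Minicozzi II, \emph{Distance between minimal surfaces and flows}, arXiv:2605.10589.

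\bibitem{Dom} Y.~Domar, \emph{On the existence of a largest subharmonic minorant of a given function}, Ark. Mat. \textbf{3} (1957).

\bibitem{FS} C.~Fefferman and E.~M.~Stein, \emph{$H^p$ spaces of several variables}, Acta Math. \textbf{129} (1972).

\bibitem{FX} F.~Fontenele and F.~Xavier, \emph{A Riemannian Bieberbach estimate}, arXiv:0905.2604.

\bibitem{FW} F.~Forstneri\v c and E.~F.~Wold, \emph{Bordered Riemann surfaces in $\C^2$}, J. Math. Pures Appl. \textbf{91} (2009).

\bibitem{Hel} F.~H\'elein, \emph{Harmonic maps, conservation laws and moving frames}, Cambridge University Press, 2002.

\bibitem{MR} W.~H.~Meeks III and H.~Rosenberg, \emph{The uniqueness of the helicoid}, Ann. of Math. \textbf{161} (2005).

\bibitem{Neel} R.~W.~Neel, \emph{A martingale approach to minimal surfaces}, J. Funct. Anal. \textbf{256} (2009).

\bibitem{Rue} R.~A.~R\"uedy, \emph{Embeddings of open Riemann surfaces}, Comment. Math. Helv. \textbf{46} (1971).

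\bibitem{Wh} B.~White, \emph{Controlling area blow-up in minimal or bounded mean curvature varieties}, J. Differential Geom. \textbf{102} (2016).

\bibitem{Zal} L.~Zalcman, \emph{A heuristic principle in complex function theory}, Amer. Math. Monthly \textbf{82} (1975).

\end{thebibliography}

\end{document}
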